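# The Creep Law for an Elastic Line in a Random Environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** An elastic line at positive temperature, pushed through a random potential by a small force $F$, advances by thermal activation. The creep law, predicted in 1987 by Ioffe and Vinokur and by Nattermann, states that its speed behaves like $\exp\{-\mathrm{const}\cdot F^{-1/4}\}$.

We prove this law for the heat-bath dynamics of a line in a white noise potential: the lower and upper speeds lie between $\exp\{-CF^{-1/4}\}$ and $\exp\{-cF^{-1/4}\}$. Both bounds come from one finite-box criterion of polynomial type. It is obtained by adapting the renormalisation that Berger, Drewitz and Ramírez devised for random walk in random environment.

In particular, the line is ballistic under every positive force, although its linear mobility is zero.

## 1. Introduction and statement of the main result Theorem 1.3 (Creep law)

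### 1.1 Introduction

An elastic line in a random potential is a basic model for domain walls in thin magnetic films, for dislocations, and for vortices in superconductors. At zero temperature, impurities pin the line until the driving force exceeds a threshold. At positive temperature the line is expected to move under any force, but extremely slowly. This motion is called *creep*.

Ioffe and Vinokur [IV87] and Nattermann [Nat87] predicted its speed by a scaling argument; see also Feigel'man et al. [FGLV89]. A piece of length $L$ wanders by $L^{2/3}$, and its free energy fluctuates by $L^{1/3}$. Moving it to the next favourable position gains work of order $FL^{5/3}$. The two energies balance at $L\approx F^{-3/4}$, which suggests an activation time of $\exp\{\mathrm{const}\cdot F^{-1/4}\}$. The exponent $1/4$ was later measured in magnetic films by Lemerle et al. [LFC+98]. It is also supported by the functional renormalisation group [CGL00] and by numerical work [KRGK09].

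The argument makes two assumptions about the dynamics. The first is that the barriers between favourable positions scale like the free energy fluctuations; see Mikheev, Drossel and Kardar [MDK95]. The second is that typical barriers determine the speed. This one is delicate, because waiting times are exponential in the barrier height and an infinite line meets arbitrarily deep traps; see Vinokur, Marchetti and Chen [VMC96].

### 1.2 Basic notation and known results

Fix $\beta>0$ and a white noise $\xi$ on $\mathbb R^2$. We consider lines with formal energy $\int(\frac12u'(s)^2-\beta\xi(s,u(s)))\,ds$, that is, the continuum directed random polymer of Alberts, Khanin and Quastel [AKQ14]. The partition function $Z_{s,s'}(a,b)$ of lines from $(s,a)$ to $(s',b)$ is the solution of
$$\partial_{s'}Z=\tfrac12\partial_b^2Z+\beta\xi Z,\qquad Z_{s,s}(a,\cdot)=\delta_a.$$
Let $\kappa_k$ be the centred Gaussian density of variance $k$. For integers $j<k$ put
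$$\Phi_{j,k}(a,b):=\ln\frac{Z_{j,k}(a,b)}{\kappa_{k-j}(b-a)}+\frac{\beta^4(k-j)}{24}.$$

The static exponents of this model were established in [BQS11] and [ACQ11]. We shall use the following facts.

**Theorem 1.1 (Known static properties).** *There is a version of $Z$ with these properties.*

- **(CK)** *Almost surely $Z$ is continuous and positive, and $Z_{j,k}(a,b)=\int Z_{j,x}(a,y)Z_{x,k}(y,b)\,dy$ for all $j<x<k$ and all $a,b$.*
- **(IID)** *The fields $\Phi_{x,x+1}$, $x\in\mathbb Z$, are independent and identically distributed.*
- **(SYM)** *For $c,c'\in\mathbb R$, each of the fields $\Phi_{j,k}(a+c,b+c')$, $\Phi_{j,k}(-a,-b)$ and $\Phi_{j,k}(b,a)$ has the law of $\Phi_{0,k-j}(a,b)$.*
- **(TP)** *Almost surely $Z_{j,k}(a,b)Z_{j,k}(a',b')\ge Z_{j,k}(a,b')Z_{j,k}(a',b)$ whenever $a\le a'$ and $b\le b'$.*
- **(KPZ)** *For every $r\ge1$,*
$$\sup_{k\ge1}\;k^{-r/3}\,\mathbb E\sup_{0\le b\le k^{2/3}}|\Phi_{0,k}(0,b)|^r<\infty.$$
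- **(BM)** *Let $B$ be a two-sided Brownian motion independent of $\xi$, and let $\lambda\in\mathbb R$. Then $y\mapsto\ln\int e^{\beta B(a)+\lambda a}Z_{0,k}(a,y)\,da$ has the same increments in law as $y\mapsto\beta B(y)+\lambda y$.*

For the first four properties see [AKQ14] and [AJRS22]. Property (KPZ) is a weak form of the one-point tail bounds of Corwin and Ghosal [CG20a, CG20b], combined with the spatial fluctuation bounds of Corwin, Ghosal and Hammond [CGH21]; for bounded $k$ see also [AJRS22]. Property (BM) is due to Bertini and Giacomin [BG97]; see also [FQ15]. General $\beta$ reduces to $\beta=1$ by scaling.

We call $\omega:=(\Phi_{x,x+1})_{x\in\mathbb Z}$ the *environment*. By (CK) it determines all the $Z_{j,k}$.

We now define the dynamics. The force acts at the integers, and for each $x\in\mathbb Z$ the piece of line over $(x-1,x+1)$ is resampled from equilibrium at rate one. It suffices to record the heights $u(x)\in\mathbb R$ at the integers. Thus each site has an independent Poisson clock of rate one, whose rings carry independent uniform marks $\zeta\in(0,1)$. At a ring at $x$, let $a=u(x-1)$ and $b=u(x+1)$. Then $u(x)$ is replaced by the $\zeta$-quantile $Q_x(a,b,F;\zeta)$ of the density proportional to
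$$y\mapsto Z_{x-1,x}(a,y)\,Z_{x,x+1}(y,b)\,e^{Fy}.\tag{1.1}$$
This function is integrable by (4.1) below. The usual graphical construction defines a process $(u_t)_{t\ge0}$ with $u_0\equiv0$. We write $\mathbb P$ for the joint law of environment, rings and marks, and set
$$v_-(F):=\liminf_{t\to\infty}\frac{u_t(0)}t,\qquad v_+(F):=\limsup_{t\to\infty}\frac{u_t(0)}t.$$
For this model the prediction reads as follows.

**Conjecture 1.2 ([IV87], [Nat87]).** *The speeds $v_\pm(F)$ are positive for $F>0$, and $-\ln v_\pm(F)$ is of order $F^{-1/4}$ as $F\downarrow0$.*

The rigorous work on driven interfaces that is closest to ours concerns models without thermal activation. Dirr, Dondl and Scheutzow [DDS11] prove pinning at small forces, and Dondl and Scheutzow [DS17] prove positive speed at large forces. Bodineau and Teixeira [BT15] derive positive speed from a finite-size condition by renormalisation. Fischer and Ingmanns [FI26] give a ballisticity criterion for forced geometric motions. We are not aware of an earlier proof of either bound in Conjecture 1.2.

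### 1.3 Main result

**Theorem 1.3 (Creep law).** *For every $\beta>0$ there are $c,C,F_*\in(0,\infty)$ such that for each $F\in(0,F_*]$, almost surely,*
$$\exp\{-CF^{-1/4}\}\le v_-(F)\le v_+(F)\le\exp\{-cF^{-1/4}\}.$$

The speeds are nondecreasing in $F$ by Lemma 1.6, so we obtain the following.

**Corollary 1.4.** *Almost surely, $v_-(F)>0$ for all $F>0$, and $v_+(F)=o(F^r)$ as $F\downarrow0$ for every $r$.*

**Remark 1.5.** We do not prove that $v_-=v_+$, or that $F^{1/4}\ln v_\pm(F)$ converges. Nor do we treat Langevin dynamics in a general short-range potential, for which the static exponents are themselves unproved.

The central idea of the proof comes from Berger, Drewitz and Ramírez [BDR14]. They call a box good when its bad sub-boxes all lie in one place. Independence then squares the probability of badness from one scale to the next, so that a polynomial initial estimate suffices.

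Their walk passes the exceptional place by uniform ellipticity. Our line cannot afford to wait for such an event. Instead we let it lag behind at the exceptional place, so that its own tension supplies a large additional force there. Bending the line changes the disorder that it sees, and hence changes which sub-boxes are bad. We therefore apply the rule of [BDR14] to all the admissible bends at once.

### 1.4 Some further notation

The constants $c,C\in(0,\infty)$ may vary from line to line. A quantity is $O(A^{-\infty})$ if, for every $r$, it is at most $C_rA^{-r}$ with $C_r$ depending only on $r$ and $\beta$. We write $\Delta g(x):=g(x+1)-2g(x)+g(x-1)$.

For $g:\mathbb Z\to\mathbb R$, let $\omega^g$ be the environment formed by the fields $\Phi_{x,x+1}(a+g(x),b+g(x+1))$. Part (b) below is the statistical tilt symmetry of the physics literature; see [SVBO88].

**Lemma 1.6.**

(a) *$Q_x(a,b,F;\zeta)$ is nondecreasing in $a$, $b$ and $F$. Hence evolutions with the same rings and marks remain ordered if their initial heights, boundary heights and forces are ordered.*

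(b) *For deterministic $g$, the environment $\omega^g$ has the law of $\omega$. An update of $u$ at $x$ with force $F$ in $\omega$ is an update of $u-g$ with force $F+\Delta g(x)$ in $\omega^g$.*

(c) *If $u$ evolves with force $F$, then $-u$ evolves with force $-F$, in an environment and with marks of the original law.*

*Proof.* By (TP), the densities (1.1) have monotone likelihood ratios in $a$, $b$ and $F$. This gives (a). The first claim in (b) follows from (IID) and (SYM). For the second, substitute $u=g+\tilde u$ in the two Gaussian factors of (1.1). The only new factor that depends on $\tilde u(x)$ is $e^{\tilde u(x)\Delta g(x)}$. For (c), use (IID), (SYM) and the marks $1-\zeta$. ∎

## 2. Proof of Theorem 1.3 (Creep law)

Subsection 2.1 states a finite-box criterion and two estimates that verify it. Subsection 2.2 combines them.

### 2.1 Auxiliary results (Propositions 2.2, 2.3 and 2.4)

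Let $L\ge1$ be an integer, $H>0$ and $F\in\mathbb R$. The *box process* $U$ lives on $\{-3L,\dots,3L\}$. Its two end heights are frozen at $-H$, and the other heights start from $0$. It is updated with force $F$, but has a *floor*: a new value below $-H$ is replaced by $-H$. We call $\{|x|\le L\}$ the *core*.

**Definition 2.1 (Good boxes).** Let $w\ne0$ and $T:=H/|w|$. The box $(L,H,F,w)$ is *good* if

(i) $U_t(x)>-H$ for all $t\le T$ and all $x$ in the core;

(ii) $U_T(x)\ge wT$ for all $x$ in the core.

Otherwise it is *bad*. We write $p(L,H,F,w)$ for the probability that it is bad.

By Lemma 1.6(a), $p$ is nonincreasing in $F$. For $w<0$, condition (ii) follows from (i). After reflection, negative values of $w$ will give the upper bound on the speed.

In the next three statements we use the abbreviations
$$n:=3L,\qquad H:=An^{2/3}.\tag{2.1}$$

**Proposition 2.2 (Polynomial criterion).** *There is $A_0$ such that the following holds for all integers $A\ge A_0$ and $L\ge1$. Let $F\ge-H/L^2$, and let $w$ satisfy*
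$$|w|\le\tfrac18,\qquad A^{-1}L^{1/3}\le\ln(1/|w|)\le A^2L^{1/3}.\tag{2.2}$$
*If $p(L,H,F,w)\le A^{-10^4}$, then almost surely*
$$v_-(F+L^{-4/3})\ge w-|w|/2.$$

**Proposition 2.3 (Crossing estimates).** *Uniformly in $L\ge1$, for real $A\ge1$,*
$$p\big(L,H,H/L^2,H\exp\{-A^{3/2}n^{1/3}\}\big)=O(A^{-\infty}).\tag{2.3}$$
*In addition,*
$$p(1,A,6A,1)=O(A^{-\infty}).\tag{2.4}$$

**Proposition 2.4 (Trapping estimate).** *One has*
$$\limsup_{L\to\infty}\;p\Big(L,H,-\frac{H}{108L^2},-H\exp\{-n^{1/3}/A\}\Big)=O(A^{-\infty}).$$

These are proved in Sections 3, 4 and 5, respectively. Section 3 uses Proposition 2.3. Sections 4 and 5 do not depend on Section 3.

### 2.2 Proof of Theorem 1.3 (assuming Propositions 2.2, 2.3 and 2.4)

Fix an integer $A\ge\max\{A_0,108\}$ so large that the bounds in (2.3) and Proposition 2.4 are smaller than $A^{-10^4}$. For all large $L$, the values of $w$ in these two estimates satisfy (2.2). Note also that
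$$2AL^{-4/3}\le H/L^2\le3AL^{-4/3}.$$
Proposition 2.2 and monotonicity in the force therefore give, almost surely,
$$v_-(4AL^{-4/3})\ge\tfrac12e^{-A^2L^{1/3}},\qquad v_-(-L^{-4/3})\ge-\tfrac32e^{-L^{1/3}/A}.$$
By Lemma 1.6(c), the second bound implies that $v_+(L^{-4/3})\le\frac32e^{-L^{1/3}/A}$ almost surely.

Given a small $F>0$, take $L=\lceil(4A/F)^{3/4}\rceil$ for the lower bound and $L=\lfloor F^{-3/4}\rfloor$ for the upper bound. Monotonicity in the force completes the proof. ∎

## 3. Proof of Proposition 2.2 (Polynomial criterion)

### 3.1 Renormalisation step

**Lemma 3.1.** *Let $\ell\ge1$ and $L\ge4\ell$ be integers. Let $h,H>0$, $K\ge0$ and $\delta\in(0,\frac12]$ satisfy*
$$60K\ell L+2h\le\delta H/2,\tag{3.1}$$
*and put $N:=75(L/\ell)^2H/h$. Then for all $F$ and all $w\neq0$,*
$$p\big(L,H,F+8H/L^2,w-\delta|w|\big)\le N^2p(\ell,h,F,w)^2+Np(\ell,h,F+K,w).\tag{3.2}$$
*If $K=0$, the first term on the right may be omitted.*

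*Proof.* Set
$$w':=w-\delta|w|,\quad T:=H/|w'|,\quad\tau:=h/|w|,\quad I:=\lceil T/\tau\rceil,\quad E:=60K\ell L.$$
Then $\frac23H\le|w|T\le2H$ and $Ih\le3H$. Let $U$ be the process of the large box.

*The bends.* Let $Y:=\ell\mathbb Z\cap[-2L,2L]$. For $y\in Y$ and $0\le i\le I$ define
$$G_{y,i}(x):=iw\tau+\frac K2\sum_{x':|x'-y|\le8\ell}|x-x'|-E-4H\big((|x|/L-1)_+\big)^2.$$
For $|x|\le3L$, the term containing $K$ lies in $[0,E]$. Consequently
$$G_{y,0}\le0\ \text{ on }[-3L,3L],\qquad G_{y,i}(x)\le-H\ \text{ for }2L\le|x|\le3L.\tag{3.3}$$
Moreover,
$$\Delta G_{y,i}(x)\ge K\,\mathbf 1_{\{|x-y|\le8\ell\}}-8H/L^2.\tag{3.4}$$

*The exceptional place.* Let $y,z\in Y$ and $0\le i<I$. To the triple $(y,i,z)$ we attach a copy of the box $(\ell,h,F,w)$. It is centred at $z$, starts at time $i\tau$, and uses the environment $\omega^{G_{y,i}}$ with the given rings and marks. We also attach its *reinforced* version, which has force $F+K$. There are at most $N$ triples.

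Let $\mathcal E$ be the event that all the reinforced boxes are good, and that no two bad unreinforced boxes have centres at distance at least $6\ell$. Boxes that far apart use disjoint sets of fields and clocks, whatever their values of $y$ and $i$. By (IID) and Lemma 1.6(b), $\mathbb P(\mathcal E^c)$ is at most the right-hand side of (3.2). If $K=0$, the first requirement in $\mathcal E$ implies the second.

Assume that $\mathcal E$ occurs. Let $y$ be the centre of some bad unreinforced box, or $y=0$ if there is none. Write $G_i:=G_{y,i}$.

For each $i$ and $z$, select the unreinforced box of $(y,i,z)$ if $|z-y|\ge6\ell$, and the reinforced one otherwise. Every selected box is good. A selected reinforced box lies within distance $8\ell$ of $y$. So by (3.4), the force acting on $U-G_i$ inside a selected box is at least the force of that box.

*The comparison.* We claim that on $[-3L,3L]$,
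$$U_{i\tau}\ge G_i\quad(i\le I),\qquad U_t\ge G_i-h\quad\big(i<I,\ i\tau\le t\le(i+1)\tau\big).\tag{3.5}$$
For $|x|\ge2L$ both inequalities follow from (3.3) and the floor. Also $U_0\ge G_0$ by (3.3).

Suppose that $U_{i\tau}\ge G_i$, and let $V$ be the process of a selected box starting at time $i\tau$. As long as the second inequality in (3.5) has not failed anywhere, we have $U-G_i\ge V$ on that box. This follows by induction over the rings from Lemma 1.6, since the floor and the end heights of $V$ equal $-h$.

Suppose that the second inequality first fails at a ring at $x$. Then $|x|<2L$, so $x$ lies in the core of a selected box. That box is good, so the new value of $V(x)$ exceeds $-h$ and is not produced by the floor. By Lemma 1.6, the new value of $U(x)-G_i(x)$ is at least as large, which is a contradiction.

The comparison therefore lasts until time $(i+1)\tau$. Condition (ii) for the selected boxes then gives $U_{(i+1)\tau}\ge G_{i+1}$. This proves (3.5).

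On the core of the large box, (3.5) and (3.1) yield
$$U_t\ge wt-E-2h\ge wt-\delta H/2\qquad(t\le T).$$
Since $wT\ge w'T+\frac23\delta H$, we get $U_T>w'T$, which is (ii). If $w>0$, the same display gives $U_t\ge-H/4$. If $w<0$, it gives $U_t\ge wT-\delta H/2>w'T=-H$. Thus (i) holds as well. ∎

### 3.2 Reinforced boxes

We next bound the last term in (3.2). Fix an integer $L_0\ge1$. For integers $m\ge1$ put
$$\gamma:=L_0^{-4/3},\qquad L[m]:=mL_0,\qquad H[m]:=m^{1.9}L_0^{2/3},\qquad K[m]:=\gamma m^{1/4}.$$
Note that $H[m]/L[m]^2=\gamma m^{-0.1}$.

**Lemma 3.2.** *Uniformly in $L_0$ and in all $w$ satisfying*
$$|w|\le\tfrac14,\qquad m^{-0.01}L_0^{1/3}\le\ln(1/|w|)\le mL_0^{1/3},\tag{3.6}$$
*one has $p(L[m],H[m],K[m]/2,w)=O(m^{-\infty})$.*

*Proof.* Let $m$ be large, drop the argument $[m]$, and put $T:=H/|w|$. We have $H=A(3L)^{2/3}$ for some $A\ge m$. Also $T\le\exp\{A^{3/2}(3L)^{1/3}\}$ and $H/L^2\le K/2$. By (2.3), condition (i) fails with probability $O(m^{-\infty})$. It remains to treat (ii) for $w>0$.

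Put $A':=m^{0.01}$. We choose a smaller box $(\ell,h,F_1,w_1)$ in one of two ways.

If $L_0\ge m^{0.1}$, take the box of (2.3) with length parameter $\ell:=\lfloor L_0m^{-0.1}\rfloor$ and with $A'$ in place of $A$. Then
$$w_1\ge\exp\{-2m^{-0.018}L_0^{1/3}\}\ge4w.$$
The last step uses (3.6) and $m^{-0.01}L_0^{1/3}\ge m^{0.02}$.

If $L_0<m^{0.1}$, take the box $(1,A',6A',1)$ of (2.4). Again $w_1\ge4w$, and in this case $\gamma>m^{-2/15}$.

In both cases the small box is bad with probability $O(m^{-\infty})$, and
$$F_1\le C\gamma m^{0.15},\qquad m\le L/\ell\le2m^{1.1},\qquad m\le H/h\le Cm^2.$$
In particular $F_1+16H/L^2\le K/2$. Lemma 3.1, applied without reinforcement and with $\delta=\frac12$, gives
$$p(L,2H,K/2,w_1/2)=O(m^{-\infty}).$$

This last box has duration $T_1=4H/w_1\le T$. Run a copy of it, lowered by $H$, during $[T-T_1,T]$. The copy starts at $-H$, and its floor and end heights are $-3H$. It therefore stays below the process of the original box, which never goes below $-H$. If the copy is good, it ends at height at least $H$ on the core. This gives (ii). ∎

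### 3.3 Proof of Proposition 2.2

Take $L_0:=L$. Define $m_1:=A^{200}$ and $m_{k+1}:=\lfloor m_k^{3/2}\rfloor$. Starting from $F_0:=F$ and $w_0:=w$, set
$$\delta_k:=m_k^{-1/30},\qquad F_k:=F_{k-1}+8\gamma m_k^{-0.1},\qquad w_k:=w_{k-1}-\delta_k|w_{k-1}|.$$
If $A_0$ is large, then for all $k$,
$$-3A\gamma\le F_k\le F+\gamma/2,\qquad|w_k-w|\le|w|/5.\tag{3.7}$$
Together with (2.2), this shows that $w_k$ satisfies (3.6) with $m=m_k$ for every $k\ge1$. We prove that
$$p_k:=p(L[m_k],H[m_k],F_k,w_k)\le m_k^{-40}\qquad(k\ge1).\tag{3.8}$$

*Induction start.* Apply Lemma 3.1 to the given box, with $K=0$ and $\delta=\delta_1$. Condition (3.1) holds and $N\le m_1^4$. Hence $p_1\le m_1^4A^{-10^4}=m_1^{-46}$.

*Induction step.* Apply Lemma 3.1 between levels $k$ and $k+1$, with $K=K[m_k]$ and $\delta=\delta_{k+1}$. The left-hand side of (3.1) is at most $62m_k^{2.75}L_0^{2/3}$, and the right-hand side is at least $\frac14m_k^{2.8}L_0^{2/3}$. Thus (3.1) holds. Furthermore $N\le m_k^2$, and $F_k+K[m_k]\ge K[m_k]/2$ by (3.7). For $A_0$ large, Lemma 3.2 now yields
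$$p_{k+1}\le m_k^4m_k^{-80}+m_k^2m_k^{-100}\le m_k^{-60}\le m_{k+1}^{-40}.$$

*Passage to the infinite line.* Let $u$ have force $F+\gamma$, and put $\bar w:=w-|w|/2$. For a large integer $T$, choose $k$ with $m_k\le T^{1/3}<m_{k+1}$. Then $m_k>T^{2/9}$. Set $w':=w_k-|w_k|/10$, so that $w'\ge\bar w$ by (3.7).

Since $H[m_k]=o(T)$, we may apply Lemma 3.1 to the box of level $k$, with $K=0$ and $\delta=1/10$. Together with (3.8) it gives
$$p(T^2,|w'|T,F+\gamma,w')\le75T^5m_k^{-40}\le T^{-3}.$$

If this box is good, its floor is never used in the core up to time $T$. Its process then agrees with $u$ at the origin at time $T$, unless a discrepancy travels there from outside the core. That requires at least $T^2$ rings in order at consecutive sites on one side, which has probability at most $2T^{T^2}/(T^2)!$. Hence, for large $T$,
$$\mathbb P(u_T(0)<\bar wT)\le2T^{-3}.$$

Finally, stop at the first $t\in[T-1,T]$ with $u_t(0)<\bar wT$, if there is one. With conditional probability at least $e^{-1}$, the clock at $0$ does not ring in $(t,T]$. Therefore
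$$\mathbb P\Big(\inf_{T-1\le t\le T}u_t(0)<\bar wT\Big)\le2eT^{-3}.$$
The Borel–Cantelli lemma gives $v_-(F+\gamma)\ge\bar w$ almost surely. ∎

## 4. Proof of Proposition 2.3 (Crossing estimates)

In this section and the next we use (2.1). We take $A$ larger than a constant that does not depend on $n$, and put
$$D:=An^{1/3},\qquad R:=A^3n^{2/3},\qquad q:=(4/5)^{1/12}.$$
Note that $H^2/n=AD$ and $R^2/n=A^5D$.

### 4.1 Regular environments

We split integer intervals recursively. An interval $(j,k)$ of length $\ell=k-j\ge3$ has the *marked points*
$$j,\qquad j':=j+\lfloor\ell/3\rfloor,\qquad k':=k-\lfloor\ell/3\rfloor,\qquad k.$$
Its two *children* are $(j,k')$ and $(j',k)$. They overlap, and their lengths lie in $[2,4\ell/5]$. An interval of length $2$ is a leaf, and its three points are marked.

Consider the four trees with roots $(-n,n)$, $(-n,0)$, $(0,n)$ and $(-1,1)$. A node of depth $i$ has length at most $2nq^{12i}$. Every interior site of a root is the midpoint of a leaf of its tree.

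**Definition 4.1.** An environment is *regular* if, for every node of depth $i\ge0$ and any two of its marked points $x<x'$,
$$|\Phi_{x,x'}(a,b)|\le Dq^i\Big(1+\frac{|a|+|b|}R\Big)\qquad\text{for all }a,b\in\mathbb R.$$
We call such pairs $(x,x')$ *controlled*.

**Lemma 4.2.** *Uniformly in $n$, the environment is regular with probability $1-O(A^{-\infty})$.*

*Proof.* Write $Z=Z_{0,k}$ and $s=k^{2/3}$. For $a,b\in[0,s]$, property (TP) gives
$$\frac{Z(a,0)Z(0,b)}{Z(0,0)}\le Z(a,b)\le\frac{Z(a,0)Z(s,b)}{Z(s,0)}.$$
So the maximum of $|\Phi_{0,k}|$ over $[0,s]^2$ is at most $k^{1/3}$ plus three times its maximum over the boundary of this square. By (KPZ) and (SYM), the maximum over any translate of the square has $r$-th moment at most $C_rk^{r/3}$. Summing over a tiling of the plane, with $r>8$, shows that
$$|\Phi_{0,k}(a,b)|\le X_k\,k^{1/3}\Big(1+\frac{|a|+|b|}{k^{2/3}}\Big)^{1/4},\tag{4.1}$$
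where every moment of $X_k$ is bounded uniformly in $k$.

For $k\le2nq^{12i}$, the right-hand side of (4.1) is at most
$$2X_kA^{3/4}n^{1/3}q^{2i}\Big(1+\frac{|a|+|b|}R\Big).$$
Thus a pair at depth $i$ violates Definition 4.1 with probability at most $C_rA^{-r/4}q^{ir}$. There are at most $24\cdot2^i$ such pairs. For large $r$ the sum over $i$ converges. ∎

We shall use the following estimate repeatedly. Suppose that the density of $Y$ is proportional to $e^{\theta(y)}$ times the Gaussian density of mean $m$ and variance $\sigma^2$. Then
$$|\theta(y)|\le M+\frac{(y-m)^2}{8\sigma^2}\ \text{ for all }y\quad\Longrightarrow\quad P(|Y-m|>t)\le3e^{2M-t^2/(4\sigma^2)}.\tag{4.2}$$
Indeed, with $\mathcal N$ standard normal,
$$Ee^{(Y-m)^2/(4\sigma^2)}\le e^{2M}\frac{Ee^{3\mathcal N^2/8}}{Ee^{-\mathcal N^2/8}}=\sqrt5\,e^{2M}.$$

In a regular environment, let $(j,x)$ and $(x,k)$ be controlled. If $|a|,|b|,|m|\le R$ and $\sigma^2\le n$, then
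$$|\Phi_{j,x}(a,y)+\Phi_{x,k}(y,b)|\le6D+\frac{2D|y-m|}R\le7D+\frac{(y-m)^2}{8\sigma^2}.\tag{4.3}$$

Let $\mu_{j,k}^{a,b}$ be the law of $(u(x))_{j<x<k}$ with density proportional to
$$\prod_{x=j}^{k-1}Z_{x,x+1}(u(x),u(x+1)),\qquad u(j)=a,\quad u(k)=b.$$
It has the spatial Markov property, and it is reversible for each update at zero force. We write $\bar u$ for the affine interpolation of its end heights.

**Lemma 4.3.** *In a regular environment the following hold.*

(a) *If $(j,x)$ and $(x,k)$ are controlled and $|a|,|b|\le R$, then for all $t>0$,*
$$\mu_{j,k}^{a,b}\big(|u(x)-\bar u(x)|>t\big)\le3\exp\{14D-t^2/(k-j)\}.$$

(b) *If $(j,k)$ is a root, $|a|,|b|\le R/2$ and $H/12\le t\le R/2$, then*
$$\mu_{j,k}^{a,b}\big(\max|u-\bar u|>t\big)\le\exp\{-ct^2/n\}.$$

*Proof.* By (CK), the density of $u(x)$ is proportional to $\exp\{\Phi_{j,x}(a,y)+\Phi_{x,k}(y,b)\}$ times a Gaussian density of mean $\bar u(x)$ and variance at most $(k-j)/4$. So (a) follows from (4.2) and (4.3).

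For (b), put $t_i:=(1-q)q^it$. Call a node of depth $i$ *exceptional* if its end heights lie in $[-R,R]$ and one of its marked heights differs from their affine interpolation by more than $t_i$. Since $\sum_it_i=t$, induction over the depth shows that $\max|u-\bar u|\le t$ when no node is exceptional. By (a) and the Markov property, an exceptional node exists with probability at most
$$\sum_{i\ge0}6\cdot2^i\exp\Big\{14D-\frac{(1-q)^2t^2}{2n}\,q^{-10i}\Big\}.$$
As $t^2/n\ge AD/144$, this sum is at most $e^{-ct^2/n}$ for large $A$. ∎

### 4.2 Relaxation in a box

For a measure $\mu=\mu_{j,k}^{a,b}$, let $\mathcal D(f):=\sum_{j<x<k}\mu(\mathrm{Var}_xf)$ be the Dirichlet form of the dynamics. Here $\mathrm{Var}_x$ is the variance given all heights except $u(x)$.

The next lemma says that barriers are no larger than the free energy fluctuations, up to constants. Its proof is the classical recursion over overlapping blocks (see [Mar99]), with a comparison to a Gaussian law at each step.

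**Lemma 4.4.** *Put $\eta:=\exp\{-A^2D\}$. In a regular environment, for $\mu=\mu^{0,0}_{-n,n}$ and all measurable $f$ with values in $[0,1]$,*
$$\mathrm{Var}_\mu f\le\Lambda\,(\mathcal D(f)+\eta),\qquad\Lambda:=e^{CD}.$$

*Proof.* Put $R_i:=(1-q^i)R$ and $D_i:=Dq^i$. Consider a node $(j,k)$ of depth $i$ that is not a leaf, with end heights $a,b\in[-R_i,R_i]$. Expectations below refer to $\mu_{j,k}^{a,b}$.

Let $\pi$ be the law of $(y,z):=(u(j'),u(k'))$, and let $\Gamma$ be the corresponding law for a Brownian bridge. Let $S$ be the set where both coordinates are within $R_{i+1}-R_i$ of their $\Gamma$-means. We have
$$(R_{i+1}-R_i)^2/(k-j)\ge cA^5D.$$
So Lemma 4.3(a) and the Gaussian tail bound give $\pi(S^c)\le\eta$ and $\Gamma(S^c)\le\eta$. On $S$ we have $|y|,|z|\le R_{i+1}$, and
$$\Big|\ln\frac{d\pi}{d\Gamma}\Big|=\big|\Phi_{j,j'}(a,y)+\Phi_{j',k'}(y,z)+\Phi_{k',k}(z,b)-\Phi_{j,k}(a,b)\big|\le12D_i.$$

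Define
$$f_1:=E[f\mid u(x),\,x\ge k'],\qquad f_2:=E[f\mid u(x),\,x\le j'],$$
and let $\varphi(z):=E[f\mid z]$ and $\psi(y):=E[f\mid y]$.

Under $\Gamma$, the correlation of $y$ and $z$ lies in $[0,\frac12]$. By Gebelein's inequality [Geb41], a function of $y$ and a function of $z$ then have correlation at most $\frac12$ in absolute value. Hence $\mathrm{Var}_\Gamma\varphi\le\frac43\Gamma((\varphi-\psi)^2)$. Changing measure twice on $S$, we obtain
$$\mathrm{Var}_\pi\varphi\le\eta+e^{12D_i}\mathrm{Var}_\Gamma\varphi\le3e^{24D_i}\big(\eta+E(\varphi-\psi)^2\big).$$

Given $(y,z)$, the variables $f_1$ and $f_2$ are independent, with means $\varphi$ and $\psi$. Thus
$$E(f_1-\varphi)^2+E(\varphi-\psi)^2\le E(f_1-f_2)^2\le2E(f-f_1)^2+2E(f-f_2)^2.$$
Since $\mathrm{Var}f=E(f-f_1)^2+E(f_1-\varphi)^2+\mathrm{Var}_\pi\varphi$, it follows that
$$\mathrm{Var}f\le7e^{24D_i}\big(\eta+E(f-f_1)^2+E(f-f_2)^2\big).\tag{4.4}$$

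We now show, from the leaves upwards, that $\mathrm{Var}f\le\Lambda_i(\mathcal D(f)+\eta)$ for nodes of depth $i$ with end heights in $[-R_i,R_i]$. Here $\Lambda_i:=1$ at the greatest depth, and $\Lambda_i:=35e^{24D_i}\Lambda_{i+1}$ otherwise.

For a leaf, $\mathrm{Var}f=\mathcal D(f)$. For any other node, the last two terms of (4.4) are the expected conditional variances on the two children. On $S$ the induction hypothesis applies to these children. So each term is at most $\eta+\Lambda_{i+1}(\mathcal D(f)+\eta)$, which completes the induction.

The depth is at most $C\ln n\le CD$, and $\sum_iD_i\le CD$. Hence $\Lambda_0\le e^{CD}$. ∎

### 4.3 Proof of Proposition 2.3

*Proof of (2.3).* Put $T:=\exp\{A^{1/2}D\}$, $F_0:=H/n^2$ and $F_1:=6H/n^2$. Then $F_0\le F_1\le H/L^2$.

For $i=0,1$, let $\mu_i$ be the reversible law of the dynamics without floor, with force $F_i$ and end heights $-H$. Define
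$$g_i(x):=-H+\tfrac12F_i(n^2-x^2),\qquad\mathcal A_i:=\{\max|u-g_i|\le H/4\}.$$
On $\mathcal A_0$ we have $u\le0$ everywhere and $u>-H$ on the core. On $\mathcal A_1$ we have $u\ge H$ on the core.

Subtracting $g_i$ turns these dynamics into the dynamics with zero force and zero end heights in $\omega^{g_i}$. By Lemmas 1.6(b) and 4.2, we may fix an environment for which both $\omega^{g_0}$ and $\omega^{g_1}$ are regular. Lemma 4.3(b) then gives $\mu_i(\mathcal A_i^c)\le e^{-cAD}$.

Let $\nu:=\mu_0(\cdot\mid\mathcal A_0)$. Run processes $V^0$ and $V^1$, without floor and with forces $F_0$ and $F_1$, from a common sample of $\nu$. By Lemma 1.6(a), $V^0\le V^1\le U$.

We have $\nu\le2\mu_0$, and each update of $V^0$ preserves $\mu_0$. So $V^0$ leaves $\mathcal A_0$ by time $T$ with probability at most
$$2(1+2nT)e^{-cAD}=O(A^{-\infty}).$$
This settles condition (i).

For (ii), observe that $d\mu_0/d\mu_1$ is proportional to $\exp\{-(F_1-F_0)\sum_xu(x)\}$. On the set $\{\max|u|\le3H\}$ it therefore varies by a factor of at most $e^{60AD}$. This set contains $\mathcal A_0$ and $\mathcal A_1$, so the infimum of the density over it is at most $2$. It follows that
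$$d\nu/d\mu_1\le4e^{60AD}.$$

Let $P_t$ be the semigroup of $V^1$, and let $f:=\mathbf 1_{\mathcal A_1^c}$. Since $\frac d{dt}\mathrm{Var}_{\mu_1}P_tf=-2\mathcal D(P_tf)$, Lemma 4.4 yields
$$\mathrm{Var}_{\mu_1}P_Tf\le e^{-2T/\Lambda}+\Lambda\eta\le2\Lambda\eta.$$
Consequently
$$\nu(P_Tf)\le e^{-cAD}+4e^{60AD}(2\Lambda\eta)^{1/2}=O(A^{-\infty}).$$
This settles (ii). ∎

*Proof of (2.4).* Fix an environment that is regular for $n=3$. Because of the floor, each update gives at least the value that it would give with both neighbours at $-A$.

For these neighbours and force $6A$, the Gaussian factor in (1.1) has mean $2A$ and variance $\frac12$. By (4.2) and (4.3), an update in the core gives a value below $A$ with probability at most $3\exp\{14D-A^2/2\}$, where $D=3^{1/3}A$.

The expected number of such updates up to time $T=A$ is $3A$. Some site of the core has no ring during this time with probability at most $3e^{-A}$. If neither failure occurs, the box is good. ∎

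## 5. Proof of Proposition 2.4 (Trapping estimate)

Put
$$J:=n/H=n^{1/3}/A,\qquad T:=e^J.$$
Only condition (i) has to be checked. We remove the floor, reflect the heights, and subtract the function $H(n^2-x^2)/(24n^2)$, which takes values in $[0,H/24]$. By Lemma 1.6, it then suffices to prove the following statement.

> Consider the dynamics with zero force, end heights $H$ at $\pm n$, and initial heights at most $0$. The probability that it exceeds $11H/12$ somewhere in the core by time $T$ has upper limit $O(A^{-\infty})$ as $n\to\infty$.

Write $\mu:=\mu_{-n,n}^{H,H}$. The density $\pi$ of $u(0)$ under $\mu$ is proportional to $Z_{-n,0}(H,y)Z_{0,n}(y,H)$.

We first compare $\ln\pi$ with a Brownian motion of small drift. This produces a trap of the kind familiar from one-dimensional random walk in random environment [KKS75]. Comparison with stationary solutions is a standard device; see [BQS11] and [CP15].

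**Lemma 5.1.** *With probability $1-O(A^{-\infty})$, uniformly in $n$, there is $y_*\in[2H/3,3H/4]$ such that*
$$\mu\big(u(0)\ge y_*-J^2/3\ \big|\ u(0)\le y_*\big)\le4e^{-2J}.\tag{5.1}$$

*Proof.* Let $B$ be an independent two-sided Brownian motion, and define
$$W(y):=\int e^{\beta B(a)+2Ha/n}Z_{-n,0}(a,y)\,da.$$
Let $W_+(y)$ be the contribution of $a\ge H$.

At $y=0$, the integrand is proportional to the Gaussian density of mean $2H$ and variance $n$, multiplied by $e^{\theta(a)}$, where
$$\theta(a)=\beta(B(a)-B(2H))+\Phi_{-n,0}(a,0).$$
By Brownian scaling, with probability $1-O(A^{-\infty})$ the first term is at most $D+(a-2H)^2/(16n)$ in absolute value, for all $a$. In a regular environment the second is at most $3D+(a-2H)^2/(16n)$ in absolute value. On these events, (4.2) gives
$$1-\frac{W_+(0)}{W(0)}\le3e^{8D-AD/4}\le\frac12.$$

By (TP), the ratio $W_+/W$ is nondecreasing. Using (TP) once more, we find for $0\le y'<y$ that
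$$\frac{Z_{-n,0}(H,y)}{Z_{-n,0}(H,y')}\le\frac{W_+(y)}{W_+(y')}\le2\,\frac{W(y)}{W(y')}.$$
By (SYM), the same argument applies to the right half, with a second independent Brownian motion. Hence, with probability $1-O(A^{-\infty})$,
$$\pi(y)\le4e^{X(y)-X(y')}\pi(y')\qquad\text{for all }0\le y'<y.\tag{5.2}$$
Here, by (BM) and (IID), $X$ is a Brownian motion with variance $2\beta^2$ and drift $4/J$.

The interval $[2H/3,3H/4]$ contains $\lfloor A^3/12\rfloor$ intervals of length $J^2$ with disjoint interiors. Call one of them a *trap* if the maximum of $X$ on its last third lies at least $2J$ below the minimum of $X$ on its first third. These events are independent. By scaling, their common probability is positive and depends only on $\beta$. So a trap exists with probability $1-O(A^{-\infty})$.

Let $y_*$ be the right end of a trap. By (5.2), the $\pi$-mass of its last third is at most $4e^{-2J}$ times that of its first third. This implies (5.1). ∎

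*Proof of Proposition 2.4.* Fix $A$ large, and then let $n$ be large. Fix a regular environment in which $y_*$ exists. Put
$$\mathcal A:=\{u(0)\le y_*\},\qquad\nu:=\mu(\cdot\mid\mathcal A).$$
On $[0,H]$, the density $\pi$ is at least $e^{-9D}$ times the Gaussian density of mean $H$ and variance $n/2$. Integration over $[2H/3-\sqrt n,\,2H/3]$ gives
$$\mu(\mathcal A)\ge e^{-AD/8}.\tag{5.3}$$

*The shape under $\nu$.* By Lemma 4.3(a),
$$\mu(u(0)<H/3)\le3e^{14D-2AD/9}.$$
With (5.3), this shows that $\nu(u(0)<H/3)\le e^{-cAD}$.

Given $u(0)\in[H/3,3H/4]$, the affine interpolations on the two halves are at least $H/3$ everywhere and at most $5H/6$ on the core. Apply Lemma 4.3(b) to each half with $t=H/12$. For the set
$$\mathcal S:=\{u\ge0\text{ everywhere, and }u\le11H/12\text{ on the core}\}$$
we obtain
$$\nu(\mathcal S^c)\le e^{-cAD}.\tag{5.4}$$

*Leaving $\mathcal A$ in one update.* Under $\mu$, the configurations before and after an update at $0$ both have law $\mu$. By the two parts of Lemma 4.3, the update moves $u(0)$ by more than $J^2/3$ with probability at most
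$$2\mu\Big(\Big|u(0)-\frac{u(-1)+u(1)}2\Big|>\frac{J^2}6\Big)\le6e^{14D-J^4/72}+2e^{-cA^5D}\le e^{-A^2D}.$$
The last step uses $J^4=n^{4/3}/A^4$ and the fact that $n$ is large.

Combine this with (5.1) and (5.3). An update applied to a sample of $\nu$ leaves $\mathcal A$ with probability at most
$$4e^{-2J}+e^{-cAD}.\tag{5.5}$$

*Conclusion.* Run the dynamics $V$ from a sample of $\nu$. If $V_0\in\mathcal S$, then $V$ dominates the process that we have to bound.

Condition on the times and sites of the rings. Every update preserves $\mu$. By induction, the law of $V$ after each update, restricted to the event that $V$ has not yet left $\mathcal A$, is therefore at most $\nu$.

The expected number of rings up to time $T$ is at most $2nT$. By (5.4) and (5.5), $V$ leaves $\mathcal A\cap\mathcal S$ by time $T$ with probability at most
$$(1+2ne^J)\big(4e^{-2J}+2e^{-cAD}\big).$$
Since $AD=A^3J$, this tends to zero as $n\to\infty$. By Lemmas 4.2 and 5.1, the environments that we excluded have probability $O(A^{-\infty})$. ∎

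## References

[ACQ11] G. Amir, I. Corwin and J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in 1+1 dimensions. *Comm. Pure Appl. Math.* 64, 2011.

[AJRS22] T. Alberts, C. Janjigian, F. Rassoul-Agha and T. Seppäläinen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255, 2022.

[AKQ14] T. Alberts, K. Khanin and J. Quastel. The continuum directed random polymer. *J. Stat. Phys.* 154, 2014.

[BDR14] N. Berger, A. Drewitz and A. F. Ramírez. Effective polynomial ballisticity conditions for random walk in random environment. *Comm. Pure Appl. Math.* 67, 2014.

[BG97] L. Bertini and G. Giacomin. Stochastic Burgers and KPZ equations from particle systems. *Comm. Math. Phys.* 183, 1997.

[BQS11] M. Balázs, J. Quastel and T. Seppäläinen. Fluctuation exponent of the KPZ/stochastic Burgers equation. *J. Amer. Math. Soc.* 24, 2011.

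[BT15] T. Bodineau and A. Teixeira. Interface motion in random media. *Comm. Math. Phys.* 334, 2015.

[CG20a] I. Corwin and P. Ghosal. Lower tail of the KPZ equation. *Duke Math. J.* 169, 2020.

[CG20b] I. Corwin and P. Ghosal. KPZ equation tails for general initial data. *Electron. J. Probab.* 25, 2020.

[CGH21] I. Corwin, P. Ghosal and A. Hammond. KPZ equation correlations in time. *Ann. Probab.* 49, 2021.

[CGL00] P. Chauve, T. Giamarchi and P. Le Doussal. Creep and depinning in disordered media. *Phys. Rev. B* 62, 2000.

[CP15] E. Cator and L. P. R. Pimentel. On the local fluctuations of last-passage percolation models. *Stochastic Process. Appl.* 125, 2015.

[DDS11] N. Dirr, P. W. Dondl and M. Scheutzow. Pinning of interfaces in random media. *Interfaces Free Bound.* 13, 2011.

[DS17] P. W. Dondl and M. Scheutzow. Ballistic and sub-ballistic motion of interfaces in a field of random obstacles. *Ann. Appl. Probab.* 27, 2017.

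[FGLV89] M. V. Feigel'man, V. B. Geshkenbein, A. I. Larkin and V. M. Vinokur. Theory of collective flux creep. *Phys. Rev. Lett.* 63, 1989.

[FI26] J. Fischer and J. Ingmanns. A sufficient criterion for ballistic behavior of forced geometric motions in random environment. arXiv:2611.32724, 2026.

[FQ15] T. Funaki and J. Quastel. KPZ equation, its renormalization and invariant measures. *Stoch. Partial Differ. Equ. Anal. Comput.* 3, 2015.

[Geb41] H. Gebelein. Das statistische Problem der Korrelation als Variations- und Eigenwertproblem und sein Zusammenhang mit der Ausgleichsrechnung. *Z. Angew. Math. Mech.* 21, 1941.

[IV87] L. B. Ioffe and V. M. Vinokur. Dynamics of interfaces and dislocations in disordered media. *J. Phys. C* 20, 1987.

[KKS75] H. Kesten, M. V. Kozlov and F. Spitzer. A limit law for random walk in a random environment. *Compositio Math.* 30, 1975.

[KRGK09] A. B. Kolton, A. Rosso, T. Giamarchi and W. Krauth. Creep dynamics of elastic manifolds via exact transition pathways. *Phys. Rev. B* 79, 2009.

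[LFC+98] S. Lemerle, J. Ferré, C. Chappert, V. Mathet, T. Giamarchi and P. Le Doussal. Domain wall creep in an Ising ultrathin magnetic film. *Phys. Rev. Lett.* 80, 1998.

[Mar99] F. Martinelli. Lectures on Glauber dynamics for discrete spin models. *Lecture Notes in Math.* 1717, Springer, 1999.

[MDK95] L. V. Mikheev, B. Drossel and M. Kardar. Energy barriers to motion of flux lines in random media. *Phys. Rev. Lett.* 75, 1995.

[Nat87] T. Nattermann. Interface roughening in systems with quenched random impurities. *Europhys. Lett.* 4, 1987.

[SVBO88] U. Schulz, J. Villain, E. Brézin and H. Orland. Thermal fluctuations in some random field models. *J. Stat. Phys.* 51, 1988.

[VMC96] V. M. Vinokur, M. C. Marchetti and L.-W. Chen. Glassy motion of elastic manifolds. *Phys. Rev. Lett.* 77, 1996.
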